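# On the convergence of multipoint Padé approximants of multi-valued analytic functions without compacta of minimal capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be holomorphic on an interval and have a multi-valued continuation outside a closed polar set. We prove that the diagonal rational interpolants of $f$ at the Chebyshev points converge in capacity, at an exact geometric rate, off a system of analytic arcs, and that the zeros of their denominators have a limit distribution. The same is true for roots of unity and, almost surely, for independent random nodes. No compactum of minimal capacity and no $S$-compactum is assumed to exist. We also show that the limit distribution of the nodes does not determine the outcome. For $\sqrt[3]{1+z^3}$ on a suitable interval, the Chebyshev points and random points with the same distribution give different asymptotics, and for a third table with this distribution the interpolants tend to infinity on a dense open set.

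Bibliography: 22 items.

*Keywords:* multipoint Padé approximants, Chebyshev points, distribution of poles, convergence in capacity, $S$-property.

## 1. Notations

$E$ is a Jordan arc or a Jordan curve in $\mathbb C$, and $M(E)$ is the set of unit measures on $E$. We put $V^\mu(z)=-\int\log|z-t|\,d\mu(t)$.

$\delta_Q$ is the zero counting measure of a polynomial $Q$, and $\chi$ is the chordal distance. The symbols $\overset{*}{\to}$ and $\overset{\rm cap}{\to}$ denote weak convergence and convergence in capacity on compact subsets.

$\Delta$ is the Laplacian divided by $2\pi$, so that $\Delta V^\mu=-\mu$.

$\mathcal A(E)$ is the class of functions $f$ that are holomorphic on $E$, continue meromorphically along every path in $\overline{\mathbb C}\setminus A$ for some closed polar set $A$ disjoint from $E$, and are not single-valued there. We always include $\infty$ in $A$.

Given $2n+1$ nodes on $E$, there is a nonzero pair $s_n=(P_n,Q_n)$ of polynomials of degree at most $n$ whose *remainder* $Q_nf-P_n$ vanishes at the nodes. The ratio $R_n=P_n/Q_n$ is unique and is called the multipoint Padé approximant. The nodes form an *$(E,\mu)$-table* if their counting measures, divided by $2n$, converge weakly to $\mu$.

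An inequality between subharmonic functions that holds almost everywhere holds everywhere. We use this, and the removability of polar sets, without comment. We need three further standard facts.

**(S1)** On a connected surface, a sequence of subharmonic functions $u_n$ that is locally uniformly bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function $u$. Along that subsequence, $\limsup\max_X(u_n-\psi)\le\max_X(u-\psi)$ for compact $X$ and continuous $\psi$ [13, Theorem 4.1.9].

**(S2)** If $u_1\ge u_2$ are finite subharmonic functions, then $\Delta u_1\ge\Delta u_2$ on the set $\{u_1=u_2\}$ (de la Vallée Poussin; see [16, Theorem IV.4.5]).

**(S3)** Let $\Psi_n$ be holomorphic, and let $\frac1n\log|\Psi_n|$ converge in $L^1_{\rm loc}$ to a harmonic function $u$. Then locally $\Psi_n=\Pi_ne^{n\Phi_n}$, where $\Pi_n$ is a monic polynomial of degree $o(n)$ and $\operatorname{Re}\Phi_n\to u$ uniformly. Since $\operatorname{cap}\{|\Pi_n|\le e^{-\varepsilon n}\}\to0$, it follows that $\frac1n\log|\Psi_n|\overset{\rm cap}{\to}u$.

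## 2. Statement of the problem and discussion

H. Stahl [18] proved that the classical diagonal Padé approximants of a multi-valued function with a polar singular set converge in capacity outside the compactum of minimal capacity that makes the function single-valued. The problem is to find the counterpart of this theorem when the nodes are spread over a set $E$. The basic result is conditional.

**Theorem of Gonchar–Rakhmanov** ([11]; see also [6], [17]). *Let $F$ be a finite union of analytic arcs, disjoint from $E$ and with connected complement. Suppose that $f$ is holomorphic off $F$ and has a continuous nonzero jump quasi-everywhere on $F$. Suppose also that $F$ has the $S$-property: the two normal derivatives of the Green potential $G_F^\mu$ agree on $F$. Then, for every $(E,\mu)$-table, $\frac1n\delta_{Q_n}$ tends to the balayage of $\mu$ onto $F$, and $|f-R_n|^{1/n}\overset{\rm cap}{\to}e^{-2G_F^\mu}$ off $F$.*

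Such a compactum is usually sought by minimizing a weighted capacity [15]. For functions with finitely many singular points, this succeeds when $\mu$ has finite support [5], [4], and when a circle separates $E$ from the singular points [1]. In the opposite direction, tables adapted to a prescribed contour were constructed in [2], [22]. However, V. I. Buslaev and S. P. Suetin [6] showed that the minimum need not be attained when $E$ is an interval and $\mu$ is its equilibrium or normalized Lebesgue measure. The convergence problem thus remained open even for the Chebyshev points.

We solve it without an extremal compactum. Let us say that the approximants constructed from an $(E,\mu)$-table have *Stahl asymptotics* if there is a compactum $F\supset E\cup A$ with the following properties.

$1^\circ$. Outside a discrete subset, $F\setminus(E\cup A)$ is locally an analytic arc.

$2^\circ$. $\frac1n\delta_{Q_n}\overset{*}{\to}\nu$, where $\nu$ is a unit measure on $F$.

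$3^\circ$. In $\Omega=\overline{\mathbb C}\setminus F$ there are a positive harmonic function $G$ and a holomorphic map $\tilde f:\Omega\to\overline{\mathbb C}$ such that
$$\chi(R_n,\tilde f)^{1/n}\overset{\rm cap}{\to}e^{-G},\qquad z\in\Omega .$$

$4^\circ$. There is an open set $D$ with $\mu(D)\ge\frac12$ such that $\tilde f=f$ on $D\cap\Omega$.

Here the arcs may meet $E$, and $\Omega$ may be disconnected.

**Theorem 1.** *Let $f\in\mathcal A(E)$. Suppose that either $E$ is an interval and the nodes are its Chebyshev points of the first or second kind, or $E$ is the unit circle and the nodes are the roots of unity of order $2n+1$. Then the approximants $R_n$ have Stahl asymptotics. In each component of $\Omega$, the limit $\tilde f$ is a rational expression in finitely many branches of $f$, or the constant $\infty$.*

**Theorem 2.** *Let $f\in\mathcal A(E)$. Let $\mu\in M(E)$ have support $E$ and satisfy $\mu\{|t-z|\le\varrho\}\le C\varrho^\alpha$ for all $z,\varrho$, with some $\alpha>0$. Suppose that for each $n$ the nodes are independent and have law $\mu$. Then almost surely the $R_n$ have Stahl asymptotics, with nonrandom $F,\nu,G,\tilde f$.*

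*In each component of $\Omega$, the function $\tilde f$ is a branch of $f$. The function $G$ extends continuously to $\mathbb C\setminus A$ and vanishes on $F\setminus(E\cup A)$. Its two normal derivatives agree on the arcs of this set, and $\nu=\mu+\frac12\Delta G$.*

These theorems apply, in particular, to the function constructed in [6]. Unlike the Gonchar–Rakhmanov theorem, they concern particular tables. This is unavoidable.

**Theorem 3.** *Let $f(z)=\sqrt[3]{1+z^3}$ be positive on $E=[-\frac12,L]$, and let $\mu$ be the equilibrium measure or the normalized Lebesgue measure of $E$. The following statements hold for all sufficiently large $L$.*

*(i) There is an $(E,\mu)$-table of distinct nodes for which $R_n\to\infty$ in planar measure on the compact subsets of a dense open subset of $\mathbb C$. Hence no subsequence of $R_n$ converges in capacity to a finite function in any disk.*

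*(ii) For the equilibrium measure, the pairs $(\tilde f,G)$ given by Theorems 1 and 2 are different.*

In this example, when the nodes are random, a cut runs along part of $E$, and the limits on its two sides are branches different from $f$. On such a cut the exact position of the nodes matters. The effect resembles aliasing in the sampling of signals with two frequency bands, where lattices behave worse than suitable irregular sets (cf. [14]). We do not know whether, in Theorem 1, $\tilde f$ can actually fail to be a branch of $f$.

We study the limits of $\frac1n\log|Q_n\varphi-P_n|$ for all $\varphi$ in a field containing the branches of $f$. For Theorem 1, the polynomial vanishing at the nodes is adjoined to this field.

Several ingredients have earlier sources. The use of the maximum principle on the Riemann surface, in place of orthogonality, goes back to Stahl; see [20]. In dimension two, Lemma 3 below is essentially a theorem of Eremenko, Fuglede and Sodin [9]; our proof uses the sup-convolution from the theory of viscosity solutions [8]. The auxiliary spaces in §4 follow Steinmetz's treatment of moving targets [19]. Lemmas 4 and 6 adapt the distance function and the Hopf differential of harmonic maps into trees [12]; see also [7], [21].

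## 3. Limit families

We treat two cases together.

*Case I.* The measure $\mu\in M(E)$ has a continuous potential, and the nodes form any $(E,\mu)$-table.

*Case II.* $E$ is the unit circle, $\mu$ is normalized arc length, and $0\in A$. The index $n$ runs through an infinite set. The nodes are the roots of $z^{N_n}=c_n$, where $|c_n|=1$ and $N_n/n\to2$. The pair $s_n\ne0$ has degree at most $n$, and its remainder vanishes at the nodes.

Let $Y$ be the universal covering surface of $\mathbb C\setminus A$, and let $\Gamma$ be its countable group of deck transformations. Functions and measures are lifted to $Y$ without change of notation. The branches of $f$ are meromorphic on $Y$. They generate over $\mathbb Q$ a countable field $K$, on which $\Gamma$ acts. Near a point lying over $E$, the letter $f$ denotes the branch that coincides there with the given function.

In Case I put $\Lambda=K$ and $\theta=0$. In Case II put $\Lambda=K[T,T^{-1}]$ and $\theta=2\log|z|$. Let $\mathbb F$ be the field of fractions of $\Lambda$. For $p=\sum_{j=a}^bp_jT^j$ with $p_ap_b\ne0$, put
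$$\ell(p)=\max(a\theta,b\theta).$$
We set $\ell(0)=-\infty$ and extend $\ell$ to $\mathbb F$ by $\ell(p/q)=\ell(p)-\ell(q)$.

We write $e_1,e_2$ for the standard basis of $\Lambda^2$ and $h\wedge k$ for the determinant. Put $h_\varphi=(-1,\varphi)$ for $\varphi\in K$, and $h_\infty=e_2$. At a point over $E$, a vector $h\in\Lambda^2$ is called *interpolating* if $h|_{T=1}\in Kh_f$.

A *family* is a collection of subharmonic functions $U_h\not\equiv-\infty$ on $Y$, indexed by $h\in\Lambda^2\setminus\{0\}$, with the following properties (we set $U_0=-\infty$).

- **(U1)** $U_{h+k}\le\max(U_h,U_k)$, and $U_{ph}=U_h+\ell(p)$ for $p\in\Lambda$.
- **(U2)** $U_{h\circ\gamma}=U_h\circ\gamma$ for $\gamma\in\Gamma$.
- **(U3)** $v:=\max(U_{e_1},U_{e_2})\le\log^+|z|+O(1)$.
- **(U4)** $\Delta U_h\ge2\mu$ near every point over $E$ at which $h$ is interpolating.

The function $v$ descends to a subharmonic function in $\mathbb C$ of total mass at most $1$. We abbreviate $U_{h_\varphi}$ to $U_\varphi$.

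Normalize $s_n$ by $\max_{|z|=1}\max(|P_n|,|Q_n|)=1$. For $h=(h_1,h_2)$ put $\langle s_n,h\rangle=P_nh_1+Q_nh_2$, where in Case II we substitute $T=z^{N_n}/c_n$.

**Lemma 1.** *Every subsequence has a further subsequence along which $\frac1n\log|\langle s_n,h\rangle|\to U_h$ in $L^1_{\rm loc}(Y)$ for all $h\neq 0$, where $U$ is a family and $\max_{|z|\le1}v=0$.*

We call such a $U$ a *limit family*.

*Proof.* The poles of the coefficients of $h$ do not depend on $n$ and do not affect the limit. So (S1) and a diagonal process give limits $U_h$, possibly identically $-\infty$. They satisfy (U1)–(U4) and the normalization of $v$.

The vectors with $U_h\equiv-\infty$ form a proper, saturated, $\Gamma$-invariant submodule. Suppose that it is nonzero. Then it is generated by a primitive vector $h_0$. The line spanned by $h_0|_{T=1}$ is $\Gamma$-invariant. It therefore differs from $Kh_f$, because $f$ is multi-valued.

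Consequently, at each point over $E$ we can complete $h_0$ to a basis of $\Lambda^2$ by an interpolating vector $h$. Since $U_{ah_0+bh}=U_h+\ell(b)$, we obtain $\Delta v\ge2\mu$. This contradicts (U3). ∎

The *trace* of a family is
$$\tau=\inf_{h\wedge k\ne0}\bigl(U_h+U_k-\ell(h\wedge k)\bigr)\le 2v.\tag{1}$$
It is $\Gamma$-invariant. We call the family *balanced* if $\tau+2V^\mu$ is a finite constant. Theorems 1 and 2 will follow once we know that the limit families in question are balanced.

For a finite-dimensional $K$-subspace $M\subset\Lambda^2$, put
$$\operatorname{tr}M=\min\sum_i U_{h_i},$$
where the minimum is over the $K$-bases $\{h_i\}$ of $M$. At each point, the sets $\{h\in M:U_h\le c\}$ form a flag of subspaces, and every basis adapted to this flag attains the minimum. If $\dim M=2$, we denote by $\gamma_M$ the difference between the largest and the smallest value of $U$ on $M\setminus\{0\}$.

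We extend $U$ to $\mathbb F^2$ by (U1). A basis $h,k$ of $\mathbb F^2$ is *orthogonal* at a point if there
$$U_{ah+bk}=\max(\ell(a)+U_h,\ \ell(b)+U_k)\qquad\text{for all }a,b\in\mathbb F .$$

**Lemma 2.** *Fix a point at which all $U_h$, $h\ne0$, are finite. This is so, for instance, if $\tau>-\infty$ there.*

*(a) In (1), one may fix any $h\ne0$ and take the infimum over $k$ only. A pair attains the infimum if and only if it is orthogonal.*

*(b) If $U_h-U_k\notin\theta\mathbb Z$, then the pair $h,k$ is orthogonal.*

*(c) If $\tau>-\infty$, then each $h\ne0$ belongs to an orthogonal pair, and the values of $U$ modulo $\theta\mathbb Z$ are $v$ and $\tau-v$.*

*(d) Let $\theta\ne0$, $h\wedge k\ne0$ and $M=Kh+Kk$. If $\gamma_M$ is not a positive integer multiple of $|\theta|$, then $\operatorname{tr}M=\tau+\ell(h\wedge k)$.*

*Proof.* Let $\tau_h$ be the infimum for fixed $h$. The identity $(k\wedge k')h=(h\wedge k')k-(h\wedge k)k'$ gives $\ell(k\wedge k')\le U_k+U_{k'}-\tau_h$. Hence $\tau=\tau_h$. An orthogonal pair clearly attains $\tau_h$. Conversely, suppose that $h,k$ attains $\tau$. Applying (1) to the pair $ah+bk,\,k$ gives $U_{ah+bk}\ge\ell(a)+U_h$. Similarly $U_{ah+bk}\ge\ell(b)+U_k$. This proves (a).

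Statement (b) holds because the inequality in (U1) is an equality when the two terms differ. By (b), $U$ takes at most two values modulo $\theta\mathbb Z$. A finite infimum in (a) is therefore attained, and (c) follows.

In (d), an adapted basis of $M$ is orthogonal. If $\gamma_M>0$, this follows from (b). If $\gamma_M=0$, it holds because the nonzero terms of a sum $\sum T^jm_j$ with $m_j\in M$ have distinct values of $U$. ∎

The next lemma is the analytic basis of the paper.

**Lemma 3.** *Let $M$ be a finite-dimensional space over a countable field. Let $U_h$, $h\in M\setminus\{0\}$, be subharmonic in a plane domain. Suppose that $U_{h+k}\le\max(U_h,U_k)$ and $U_{ch}=U_h$ for $c\ne0$. Then $\operatorname{tr}M$ is subharmonic.*

*Proof.* The trace commutes with decreasing limits. All $U_h$ are bounded above by their maximum over one basis. Replacing $U_h$ by $\max(U_h,-C)$, we may thus assume that they are uniformly bounded on a closed disk $B$. Put
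$$U_h^\varepsilon(z)=\max_{z'\in B}\bigl(U_h(z')-|z-z'|^2/\varepsilon\bigr).$$
These functions satisfy the same algebraic conditions and decrease to $U_h$ as $\varepsilon\downarrow0$. Each $U_h^\varepsilon+|z|^2/\varepsilon$ is convex. On a smaller disk and for small $\varepsilon$, each $U_h^\varepsilon$ is a continuous supremum of translates of $U_h$ minus constants, so it is subharmonic. It therefore suffices to treat the trace $u$ of the system $U^\varepsilon$.

Any two flags have a common adapted basis. Hence, for any two points, some sum $\sum U^\varepsilon_{h_i}$ over a basis equals $u$ at both points. This sum majorizes $u$ everywhere. It follows that $u+(\dim M)|z|^2/\varepsilon$ is convex.

By Alexandrov's theorem [10, §§6.3–6.4], the singular part of $\Delta u$ is nonnegative, and the density of the remaining part is given almost everywhere by the second-order Taylor expansion of $u$. There are countably many bases. So almost every point is a density point of a set on which $u$ coincides with one of the subharmonic sums $\sum U_{h_i}^\varepsilon$, and both functions have second-order expansions there. These expansions coincide. Thus $\Delta u\ge0$. ∎

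**Lemma 4.** *Let $U,U'$ be systems of subharmonic functions on a disk that satisfy (U1) and (U4). Suppose that they have the same trace $\tau$, and that $\tau+2V^\mu$ is harmonic. Then all $U_h$ and $U_h'$ are continuous.*

*Put $\beta_h=U'_h-U_h$ and $d=\sup_h\beta_h$. The supremum is attained, and $d$ is a nonnegative subharmonic function that vanishes only where $U=U'$. Moreover,*
$$d=U_h+U_k'-\tau-\ell(h\wedge k)\qquad\text{wherever }\beta_h<\beta_k.\tag{2}$$
*At a point where $d>0$, there is a pair with $\beta_h<\beta_k$ and $h\wedge k=1$. If the point lies over $E$, one of $h,k$ can be taken interpolating.*

*Proof.* Given $h$ and a point, choose $k$ so that the pair $h,k$ is orthogonal there. Then $U_h\ge\tau+\ell(h\wedge k)-U_k$ everywhere, with equality at that point. So $U_h$ is lower semicontinuous, and hence continuous.

Fix a point and a $U$-orthogonal pair $k_1,k_2$. Then $d=\max(\beta_{k_1},\beta_{k_2})$. On $\mathbb F^2\otimes\mathbb F^2$ define
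$$N(k_1\otimes a+k_2\otimes b)=\max(U_{k_1}+U'_a,\ U_{k_2}+U'_b).$$
This function satisfies (U1), and
$$N(h\otimes k)=U_h+U'_k,\qquad N(h\otimes k-k\otimes h)=\ell(h\wedge k)+\tau+d.$$
Therefore
$$d\le U_h+U_k+\max(\beta_h,\beta_k)-\tau-\ell(h\wedge k),$$
with equality if $\beta_h\ne\beta_k$ or if the pair is orthogonal. This proves (2). It also shows that $d$ is both an infimum and a supremum of continuous functions, so $d$ is continuous.

The equality of the traces gives $d\ge0$. By Lemma 2(c), it also gives $U=U'$ where $d=0$. Where $d>0$, it shows that $\beta_h$ cannot be independent of $h$.

By the Euclidean algorithm, any two primitive vectors are joined by a chain in which consecutive vectors form bases of $\Lambda^2$. So, at a point where $d>0$, some basis $h,k$ has $\beta_h\ne\beta_k$. Over $E$, some nonzero $K$-linear combination $h'$ of $h$ and $k$ is interpolating. Either $h'$ is proportional to one of them, or it forms a basis with each of them and $\beta_{h'}$ differs from one of $\beta_h,\beta_k$. After multiplication by a unit we have the required pair.

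For this pair, (2) and (U4) give $\Delta d\ge0$ nearby. Thus $d$ is subharmonic where it is positive, and hence everywhere. ∎

**Lemma 5.** *If $\operatorname{supp}\mu=E$, then a balanced family is unique up to a common additive constant.*

*Proof.* Let $U,U'$ both have trace $\tau=-2V^\mu$. The function $d$ is $\Gamma$-invariant and subharmonic. It is bounded, since $d\le v+v'-\tau$. Hence it is constant. Suppose that $d>0$.

Consider the vectors $h$ with $\beta_h<d$ at a given point. Apply (2) with a vector $k$ for which $\beta_k=d$ there. We find that, for any two such vectors $h,h'$,
$$U_h-U_{h'}=\ell(h\wedge k)-\ell(h'\wedge k)\tag{3}$$
near the point. For the special pair of Lemma 4 we have $U_h+U_k'=\tau+d$. For that pair, $U_h$ is therefore harmonic off $E$, and near a point over $E$,
$$\text{either}\quad\Delta U_h=0\quad\text{or}\quad\Delta U_h=2\mu.\tag{4}$$

*Case I.* By (3), the functions $U_h$ with $\beta_h<d$ define a single function $H$ on $\mathbb C\setminus A$. We have $\tau-v\le H\le v$. So $H$ extends harmonically across $A\cap\mathbb C$, and $H=\log|z|+O(1)$ at infinity. Since $\operatorname{supp}\mu$ is connected, the same alternative in (4) holds along all of $E$. The total mass of $\Delta H$ is then $0$ or $2$, whereas the growth of $H$ requires mass $1$.

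*Case II.* Off $E\cup A$ we obtain a harmonic function $H$ defined modulo $\theta\mathbb Z$. The map $\Xi=\exp(2\pi iH/\theta)$ is single-valued and smooth there. By Lemma 2(c), at each point it equals $\exp(2\pi iv/\theta)$ or $\exp(2\pi i(\tau-v)/\theta)$.

Bounded subharmonic functions belong to $W^{1,2}_{\rm loc}$, and $A$ has zero length. Hence $\Xi\in W^{1,2}$ on a small disk about any point of $A\setminus\{0,\infty\}$. A circle-valued $W^{1,2}$ map on a disk has an argument in $W^{1,2}$ [3]. So $H$ has a single-valued determination on this disk with finite Dirichlet integral, and this determination extends harmonically across $A$.

Near $0$ and $\infty$, the numbers $v$ and $\tau-v$ are both $\log^+|z|+O(1)$, while $|\theta|\to\infty$. There $H$ has a single-valued determination equal to $\log^+|z|+O(1)$. By the monodromy theorem we obtain a determination $H_-$ harmonic in $|z|<1$, and a determination $H_+$ harmonic in $|z|>1$ with $H_+=\log|z|+O(1)$.

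Since $\Delta\theta^+=2\mu$, (4) shows that $H_+$ and $H_-$ both continue harmonically across the circle, and that $H_+-H_-=j\theta$ there for an integer $j$. Comparing the fluxes through the circle gives $1=2j$, which is impossible.

In both cases $d=0$, so $U=U'$. ∎

**Lemma 6.** *If a subsequence has a balanced limit family, then $R_n$ has Stahl asymptotics along it. The data $F,\nu,G,\tilde f$ are determined by the family, and $\tilde f$ is locally an element of $K\cup\{\infty\}$. In Case I these data have the additional properties listed in Theorem 2.*

*Proof.* The function $W=2v-\tau\ge0$ is bounded and continuous on $\mathbb C\setminus A$, and subharmonic off $E$. Put
$$S=\{z\notin E\cup A:\ W(z)\in\theta(z)\mathbb Z\},\qquad F=S\cup E\cup A.$$

*The family over $\Omega$.* Near a point over $\Omega$, some pair has $U_h-U_k\notin\theta\mathbb Z$. This pair is orthogonal, so $U_h+U_k=\tau+\ell(h\wedge k)$ is harmonic. Hence $U_h$ and $U_k$ are harmonic. By orthogonality, every member of the family is harmonic over $\Omega$.

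*The set $S$.* At a point over $S$, choose an orthogonal pair with $U_h=U_k$. Put $M=Kh+Kk$ and $\gamma=\gamma_M$. We have
$$0\le\gamma\le2\max(U_h,U_k)-\tau-\ell(h\wedge k),$$
and the right side is small nearby. So in a neighborhood of the point, $\operatorname{tr}M=\tau+\ell(h\wedge k)$ is harmonic and $S=\{\gamma=0\}$. This follows from Lemma 2(d) in Case II and is trivial in Case I.

Subtract $\frac12\operatorname{tr}M$ from the functions indexed by $M$. We get a system over $K$ with zero trace. It takes the value $-\gamma/2$ on one line in $M$ and $\gamma/2$ elsewhere. The function $\gamma$ is subharmonic, and is harmonic where it is positive.

Apply Lemma 4 to this system and its translate by $\varepsilon e$, where $|e|=1$. The resulting function $2d(z)$ equals $|\gamma(z+\varepsilon e)-\gamma(z)|$ if the two distinguished lines coincide. Otherwise it equals $\gamma(z+\varepsilon e)+\gamma(z)$, and then $\gamma$ vanishes between the two points. So for almost every $z$,
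$$|\gamma(z+\varepsilon e)-\gamma(z)|\le2d(z)\le\int_0^\varepsilon|\partial_e\gamma(z+se)|\,ds.$$
Thus $|\partial_e\gamma|$ is an $L^1_{\rm loc}$ limit of subharmonic functions. Its square is therefore subharmonic, and so belongs to $W^{1,1}_{\rm loc}$.

The function $q=(\gamma_x-i\gamma_y)^2$ is a linear combination of such squares. It is holomorphic where $\gamma>0$ and vanishes almost everywhere on $\{\gamma=0\}$. Hence $\bar\partial q=0$, and $q$ is holomorphic. Near a point of $S$ at which $q\ne0$, choose a conformal coordinate, vanishing at that point, in which $q=-1$. Then $\gamma$ is a nonnegative convex function of $y$ with $|\gamma'|=1$ and $\gamma(0)=0$. That is,
$$\gamma=|y|.\tag{5}$$

If $S$ had an interior point, the identity theorem for $q$ would show that $S$ fills a component of $\mathbb C\setminus(E\cup A)$. Since $W$ is bounded, it would vanish on that component, and hence on $E$. By the maximum principle it would vanish everywhere. Then $U_f=\tau/2$, contrary to (U4). So the zeros of $q$ are isolated, and $1^\circ$ holds.

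*Convergence.* We have $\tau-v\le U_\infty\le v$. This gives $2^\circ$ with $\nu=\Delta U_\infty$.

For $\varphi\in K\cup\{\infty\}$ put
$$g_\varphi=v-U_\varphi\ge0,\qquad G=\max_\varphi g_\varphi=\gamma_{K^2}.$$
At each point at most one $g_\varphi$ is positive. In Case I we have $G=W$. In Case II, by Lemma 2(d), $G=0$ off $E$ implies $W=0$. So $G>0$ over $\Omega$. The index $\varphi$ with $g_\varphi>0$ is locally constant there, and by (U2) it defines a single-valued map $\tilde f$ on $\Omega$. For $\varphi\ne\infty$,
$$\chi(R_n,\varphi)=\frac{|Q_n\varphi-P_n|}{\sqrt{|P_n|^2+|Q_n|^2}\,\sqrt{1+|\varphi|^2}},$$
and there is a similar formula for $\varphi=\infty$. So $3^\circ$ follows from (S3).

On $E\cap\{g_f=0\}$, (S2) gives $\Delta v\ge\Delta U_f\ge2\mu$. This set therefore has $\mu$-measure at most $\frac12$, which proves $4^\circ$.

*The additional properties in Case I.* Equation (5) gives the equality of the normal derivatives. Suppose that on some component of $\{G>0\}$ the index $\varphi$ is not a branch of $f$. Then $U_f=v$ near $E$ in this component, so $\Delta G\ge2\mu$ in the component. The restriction of $G$ to the component, extended by zero, is bounded and subharmonic. It is therefore a positive constant on all of $\mathbb C\setminus A$, which contradicts $\Delta G\ge2\mu$.

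So only branches of $f$ occur. In particular $U_\infty=v=(\tau+G)/2$, and $\nu=\mu+\frac12\Delta G$. ∎

## 4. Proof of Theorem 1

We first show that *in Case II every family is balanced*.

Fix $h,k\in\Lambda^2$ with $h\wedge k\ne0$. Let $M_m$ be the $K$-span of the vectors $T^jh$ and $T^jk$, $0\le j<m$, and put
$$\tau_m=\frac1m\operatorname{tr}M_m-(m-1)\theta .$$
By Lemma 3, $\tau_m$ is subharmonic on all of $Y$, including the points over the circle. Since $M_{2m}=M_m\oplus T^mM_m$, we have $\tau_{2m}\le\tau_m$. So $\tau_\infty=\lim_j\tau_{2^j}$ is subharmonic or identically $-\infty$. We claim that
$$\tau_\infty\ge\tau+\ell(h\wedge k)\quad\text{everywhere, with equality almost everywhere.}\tag{6}$$

It suffices to consider a point at which the whole family is finite.

If $\theta=0$ there, then $U$ is constant off one $\mathbb F$-line. This line meets $M_m$ in a subspace of $K$-dimension at most $m$. Hence $\tau_m\ge\tau$, as required.

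Now let $\theta<0$; the case $\theta>0$ follows on replacing $T$ by $T^{-1}$. We may assume $U_h\le U_k$. By Lemma 2(a),
$$\tau+\ell(h\wedge k)=U_k+\inf_{p\in\mathbb F}U_{h+pk}.$$
Only those $p$ with $\ell(p)\le0$ matter. They are power series in $T$, and truncation at a high order does not change $U_{h+pk}$. So we may restrict $p$ to $K[T]$.

For such a $p$, take the basis of $M_m$ in which $T^jh$ is replaced by $T^j(h+pk)$ for $j<m-\deg p$. It gives $\tau_\infty\le U_{h+pk}+U_k$. Hence $\tau_\infty\le\tau+\ell(h\wedge k)$.

If $\tau>-\infty$, choose $p\in K[T]$ so that $h'=h+pk$ and $k$ are orthogonal. Write the elements of $M_m$ in terms of $T^jh'$ and $T^jk$, and delete the terms with $j\ge m$. This map does not increase $U$. It is an isomorphism onto the span of $T^jh'$, $T^jk$, $0\le j<m$. Therefore
$$\operatorname{tr}M_m\ge m(U_{h'}+U_k)+m(m-1)\theta,$$
and (6) is proved.

Take $(h,k)=(e_1,e_2)$. For any pair $h',k'$, the inequality $\tau_\infty+\ell(h'\wedge k')\le U_{h'}+U_{k'}$ holds almost everywhere, and hence everywhere. Together with (6), this shows that $\tau=\tau_\infty$ at every point.

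Next, $\tau\not\equiv-\infty$. Otherwise Lemma 2(d) would give $\gamma_{K^2}\ge|\theta|$ almost everywhere, that is,
$$\operatorname{tr}K^2\le2v-2\bigl|\log|z|\bigr|.$$
By Lemma 3, the left side extends to a subharmonic function in $\mathbb C$ that is not identically $-\infty$. It would be bounded above and would tend to $-\infty$ at the origin. This is impossible.

Finally, near a point over $E$, take $h=h_f$ and $k=(T-1)e_2$. Then $\ell(h\wedge k)=\theta^+=-2V^\mu$, and *every* vector of $M_m$ is interpolating. By (U4), Lemma 3 applies to the functions $U_{h'}-\theta^+$, $h'\in M_m$. It shows that $\tau_m-2\theta^+$ is subharmonic. By (6), so is $\tau-\theta^+$.

Thus $\tau+2V^\mu$ is subharmonic on $\mathbb C\setminus A$. By (1) and (U3) it is bounded above, so it is constant. The family is balanced.

By Lemmas 1 and 5, the whole sequence has a single limit family, and Lemma 6 applies. This proves the theorem for the circle.

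Now let $E=[-1,1]$ and $J(w)=(w+w^{-1})/2$. The function $f\circ J$ is holomorphic on the unit circle and continues outside the polar set $J^{-1}(A)$. It is multi-valued, because every loop in $\overline{\mathbb C}\setminus A$ can be deformed off $E$.

The pair $w^n(P_n\circ J,\,Q_n\circ J)$ has degree at most $2n$. Its remainder vanishes at the roots of $w^{4n+2}=-1$ for points of the first kind, and at the roots of $w^{4n}=1$ for points of the second kind. We are therefore in Case II, with index $2n$. The conformal map $J$ of $\{|w|>1\}$ carries $1^\circ$–$4^\circ$ to the $z$-plane, with $G$ multiplied by $2$. Theorem 1 is proved. ∎

## 5. Proof of Theorem 2

We are in Case I, so $\tau=\operatorname{tr}K^2$ is subharmonic by Lemma 3. In view of Lemmas 1, 5 and 6, it suffices to show that *almost surely every limit family is balanced*. This statement does not require $\operatorname{supp}\mu=E$.

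Let $x_1,\dots,x_{2n+1}$ be the nodes of the $n$th row. Put
$$\omega=\prod_j(z-x_j),\qquad \omega_j=\frac{\omega}{z-x_j},\qquad \eta=e^{-\sqrt n},\qquad\rho=\eta^2.$$
By the Borel–Cantelli lemma, the following holds almost surely. The nodes form an $(E,\mu)$-table. For large $n$ they are at mutual distances greater than $\eta$, and
$$\text{every disk of radius $\varrho$ contains at most }C(n\varrho^\alpha+n^{1/4})\text{ nodes}.\tag{7}$$
To get (7), apply Bernstein's inequality to the dyadic squares of side at least $n^{-1/\alpha}$.

**Lemma 7.** *Assume (7). Let $\lambda_j$ be normalized length on the circle $|z-x_j|=\rho$ or on one of its radii. Let $\Psi_n$ be holomorphic in a domain, with $\frac1n\log|\Psi_n|\to u$ in $L^1_{\rm loc}$, where $u$ is subharmonic. Suppose that the nodes $x_j$, $j\in J_n$, stay in a compact subset of the domain, and that $\frac1n\sum_{J_n}\delta_{x_j}\overset{*}{\to}\sigma$. Then*
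$$\frac1{n^2}\sum_{j\in J_n}\int\log|\Psi_n|\,d\lambda_j\to\int u\,d\sigma>-\infty .$$

*Proof.* We have $V^{\lambda_j}(z)\le\log\bigl(C/\max(|z-x_j|,\rho)\bigr)$. Put $\sigma_n=\frac1n\sum_{J_n}\lambda_j$. By (7), the nodes within distance $\varrho$ of $z$ contribute $O(\varrho^\alpha\log\frac1\varrho+n^{-1/4})$ to $V^{\sigma_n}(z)$. Hence $V^{\sigma_n}\to V^\sigma$ locally uniformly. The claim follows from the Riesz decomposition of $\frac1n\log|\Psi_n|$ and Fubini's theorem. ∎

*A bound for remainders.* Let $r=Qf-P$ range over the remainders of all normalized pairs of degree at most $n$. The functions $\frac1n\log|r|$ are bounded in $L^1_{\rm loc}$ near $E$, uniformly in $n$. Indeed, otherwise (S1) would give a sequence tending to $-\infty$ on $Y$, and hence on two different branches of $f$. This contradicts the normalization.

So $r$ has $O(n)$ zeros near $E$, and $|r'/r|=O(n/\eta)$ at distance at least $\eta/2$ from them. For fixed $r$, a random point $x_j$ therefore satisfies
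$$|r(x)|\le2|r(x_j)|\qquad\text{for }|x-x_j|\le\rho,\tag{8}$$
except with probability $O(n\eta^\alpha)$.

*Moving one node.* A nonzero remainder has finitely many zeros on $E$. So almost surely the interpolation conditions are linearly independent. Fix $j$. Let $s^1,s^2$ be a basis of the space of pairs that interpolate at all nodes other than $x_j$, and let $r^1,r^2$ be their remainders. These objects do not depend on $x_j$. Put
$$s^{(x)}=r^1(x)s^2-r^2(x)s^1.$$
After a common rescaling, $s^{(x_j)}=s_n$. Write $r_n=Q_nf-P_n$.

The polynomial $s_n\wedge s^{(x)}$ has degree at most $2n$ and vanishes at the nodes other than $x_j$. Moreover, the remainder of $s^{(x)}$ takes the value $-r_n(x)$ at $x_j$. Hence
$$s_n\wedge s^{(x)}=-\frac{Q_n(x_j)\,r_n(x)}{\omega_j(x_j)}\,\omega_j .\tag{9}$$

Fix a countable dense set of points $\zeta\in Y$ that do not lie over $E$ and are not zeros or poles of nonzero elements of $K$. For such a $\zeta$ and $h\in K^2$, the function $x\mapsto\langle s^{(x)},h\rangle(\zeta)$ is, up to a constant factor, a remainder independent of $x_j$. By (8) and the Borel–Cantelli lemma, almost surely
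$$|\langle s^{(x)},h\rangle(\zeta)|\le2|\langle s_n,h\rangle(\zeta)|$$
for all large $n$, all $j$, and $|x-x_j|\le\rho$. Consequently, at $\zeta$,
$$|s_n\wedge s^{(x)}|\,|h\wedge k|\le4\,|\langle s_n,h\rangle|\,|\langle s_n,k\rangle|.\tag{10}$$

*The trace.* Fix a realization with all the properties above, and a limit family $U$. Put $\psi=\tau+2V^\mu$ and $\kappa=\inf\psi\ge-\infty$. Since $\psi$ is upper semicontinuous, $\kappa$ is also its infimum over the points $\zeta$. From (9), (10) and (S1) we get
$$\limsup_n\ \max_j\ \max_{|x-x_j|\le\rho}\ \frac1n\log\left|\frac{Q_n(x_j)\,r_n(x)}{\omega_j(x_j)}\right|\le\kappa.\tag{11}$$

We claim that, for every $h\ne0$,
$$\Delta U_h\ge2\mu\quad\text{on }\{\psi>\kappa\}.\tag{12}$$
For $h\in Kh_f$ this follows from (U4). For any other $h$, work in a small disk free from poles of $h$, and put $\Psi_n=\langle s_n,h\rangle$. At a node we have $P_n=Q_nf$, so $|\Psi_n(x_j)|\le C|Q_n(x_j)|$.

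Let $J_n$ index those nodes in the disk for which $\Psi_n$ has no zero in $|z-x_j|\le\rho$. Pass to a limit measure $\sigma$ as in Lemma 7. The disks $|z-x_j|\le\rho$ are disjoint, so $\Delta U_h\ge2\mu-\sigma$.

For $j\in J_n$, the mean of $\log|\Psi_n|$ over the circle $|z-x_j|=\rho$ is $\log|\Psi_n(x_j)|$. The mean of $\log|\omega|$ is $\log|\omega_j(x_j)|+\log\rho$. Apply Lemma 7 to $\Psi_n$, $r_n$ and $\omega$, and use (11). For every real $\kappa'>\kappa$ we obtain
$$\int(U_h+U_f+2V^\mu)\,d\sigma\le\kappa'\,\sigma(\mathbb C).$$
If $\kappa=-\infty$, this forces $\sigma=0$. Otherwise, since $U_h+U_f\ge\tau$, it shows that $\sigma$ is carried by $\{\psi=\kappa\}$. This proves (12).

Let $\mu_1$ be the restriction of $\mu$ to $\{\psi>\kappa\}$. By (12), Lemma 3 applies to the functions $U_h+2V^{\mu_1}$. It gives $\Delta\tau\ge4\mu_1$. The set $\{\psi=\kappa\}$ is polar if $\kappa=-\infty$; if $\kappa$ is finite, (S2) gives $\Delta\tau\ge2\mu$ on it.

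Thus $\Delta\tau\ge2\mu$ everywhere. So $\psi$ is subharmonic and bounded above, and is therefore constant. Theorem 2 is proved. ∎

## 6. Proof of Theorem 3

Write $z=x+iy$ and $\xi=e^{2\pi i/3}$. Near the interval $(-1,0)$ the three branches are $f$ and $f_\pm=\xi^{\pm1}f$. We use the subscripts $\pm$ for objects attached to $f_\pm$. Note that
$$\xi h_++\bar\xi h_-=-h_f.\tag{13}$$

Let $\Sigma=\{z:z^3\in[-1,0]\}$. Let $\mathfrak g$ be the Green function of its complement with pole at infinity, and let $f^*\sim z$ be the branch of $f$ in that complement. Then $f^*=f$ on the positive axis. Also $f^*=f_+$ just above $(-1,0)$, and $f^*=f_-$ just below it. The function $t^*=2\mathfrak g\operatorname{sign}y$ is harmonic near $(-1,0)$, and
$$\partial_yt^*(x)=2\sqrt{|x|/(1+x^3)}>0.$$

Put $I=[-\frac13,-\frac14]$, and let $\mu_*$ be the normalized restriction of $\mu$ to $E\setminus I$.

**Lemma 8.** *Consider balanced limit families of real pairs in Case I, for the measure $\mu$ or $\mu_*$, and put $t=g_+-g_-$. If $L$ is large, then in a fixed neighborhood of $I$ the function $t$ is harmonic, $g_f=0$, and $U_\pm=(\tau\mp t)/2$. As $L\to\infty$, $t\to t^*$ and $\tau$ tends to a fixed constant, uniformly in this neighborhood and uniformly over the families.*

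*Proof.* The argument is the same for both measures, so we write $\mu$ for either.

*Step 1: the limit $L\to\infty$.* Take any sequence of such families with $L\to\infty$. The functions $U_\varphi$ attached to the three branches form one subharmonic function $u_L$ on the Riemann surface of $f$. Over each point, the largest of its three values is $v$, and it is attained at least twice. Pass to an $L^1_{\rm loc}$ limit $u$.

On the sheet $f^*$ over $|z|>2$, the function $u_L-\log|z|$ is nonpositive and has Riesz measure at least $2\mu$. So it is at most minus twice the Green potential of $\mu$ in that domain. The mass of $\mu$ escapes to infinity, and hence $u\le-\log|z|+O(1)$ on this sheet.

Let $u^*$ equal $-\mathfrak g$ on the sheet $f^*$ and $\mathfrak g$ on the other two sheets. The maximum of $u-u^*$ over the three sheets is bounded above and is subharmonic off $\Sigma$. Near an inner point of a segment of $\Sigma$, the function $u^*$ is harmonic on the two branches that continue $f^*$, and the third branch can be omitted from the maximum. So the maximum is subharmonic off a finite set, and is a constant $c$.

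On each sheet over $\mathbb C\setminus\Sigma$, either $u-u^*\equiv c$ or $u-u^*<c$. Equality holds on at least one sheet. It passes between the two sheets other than $f^*$, because the largest value of $u$ is attained twice. It passes across $\Sigma$, to and from the sheet $f^*$, by the maximum principle. Thus $u=u^*+c$. The normalization of $v$ gives $c=-\max_{|z|\le1}\mathfrak g$.

By the last part of the proof of Lemma 6, $\tau$ is the sum of the largest and the smallest value of $u_L$. So $\tau\to2c$ in $L^1_{\rm loc}$. This convergence is locally uniform, because $V^\mu-V^\mu(0)\to0$ locally uniformly. Furthermore,
$$g_f\pm t=2U_\mp-\tau.\tag{14}$$
Hence (S1) shows that $|t-t^*|+g_f\to0$ uniformly near $I$.

*Step 2: vanishing of $g_f$.* Since the pairs are real, $t$ is odd in $y$. The function $g_f+\tau$ equals $2v$ where $g_f>0$, and equals $\tau$ elsewhere. It majorizes $\tau$, so it is subharmonic. Hence $g_f+\lambda|y|$ is subharmonic near $I$, where $\lambda$ is $2\pi$ times the maximal density of $\mu$ there. Note that $\lambda\to0$ as $L\to\infty$.

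Fix $a>0$ with $\partial_yt^*\ge2a$ near $I$. Fix small $\varrho_0,\varepsilon_0>0$ and a real point $x_0$ close to $I$. Put $\varrho_j=4^{-j}\varrho_0$, $\varepsilon_j=2^{-j}\varepsilon_0$ and $B_j=\{|z-x_0|\le\varrho_j\}$. We construct harmonic functions $t_j$, odd in $y$, such that
$$\partial_yt_j\ge a,\qquad|t-t_j|+g_f\le\varepsilon_j\varrho_j\quad\text{on }B_j.\tag{15}$$
For large $L$ we can start with $t_0=t^*$.

Assume (15). Where $g_f>0$ we have $t=0$. So $g_f=0$ in $B_j$ for $|y|\ge b:=\varepsilon_j\varrho_j/a$. Let $x_1$ be real with $|x_1-x_0|\le\varrho_j/2$. The maximum principle in the rectangle $|x-x_1|\le\varrho_j/4$, $|y|\le b$ gives
$$g_f+\lambda|y|\le\lambda b+\frac{16\varepsilon_j}{\varrho_j}\bigl((x-x_1)^2-y^2+b^2\bigr).$$
Put $x=x_1$. On the disk $B'=\{|z-x_0|\le\varrho_j/2\}$ we obtain
$$g_f\le\varepsilon_j\varrho_j\Bigl(\frac\lambda a+\frac{16\varepsilon_j^2}{a^2}\Bigr)\le\frac{\varepsilon_j\varrho_j}8=\varepsilon_{j+1}\varrho_{j+1}.$$

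Let $t_{j+1}$ be harmonic in $B'$ with boundary values $t$. By (14), $|t-t_{j+1}|+g_f$ is subharmonic in the upper and lower halves of $B'$. It equals $g_f$ on their boundaries. This gives the second inequality in (15) for $j+1$. Also $|\nabla(t_{j+1}-t_j)|\le C\varepsilon_j$ on $B_{j+1}$, with an absolute constant $C$. So the first inequality persists if $2C\varepsilon_0\le a$.

We have shown that $g_f=0$ on $B_j\cap\{|y|\ge\varepsilon_j\varrho_j/a\}$ for every $j$. Hence $g_f$ vanishes on the vertical diameter of $B_0$. Varying $x_0$, we get $g_f=0$ near $I$. By (14), $t$ is harmonic off the real axis. It is continuous and odd, so it is harmonic across the axis as well. ∎

**Proof of (ii).** For random nodes the limit family is balanced and the pairs can be taken real, so Lemma 8 applies. Suppose that the Chebyshev points give the same pair $(\tilde f,G)$. Then they give the same functions $g_\varphi$.

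Near $I$, transfer the family of §4 to the variable $z$, using the normalization $\frac1n\log|\cdot|$. The function $\theta$ becomes a harmonic function $\vartheta$, odd in $y$, with $\Delta\vartheta^+=2\mu$. The trace satisfies $\Delta\tau=2\mu$. For this family, $U_--U_+=t$ is harmonic and $\gamma_{K^2}=|t|$.

On $I$ put $\kappa=\partial_yt/\partial_y\vartheta$. After multiplication by a suitable constant, this function tends to
$$\sqrt{|x|\,(x+\tfrac12)/(1+x^3)}$$
as $L\to\infty$. So $\kappa$ is nonconstant for large $L$. Then $t\notin\vartheta\mathbb Z$ almost everywhere, and Lemma 2(d) gives $U_++U_-=\tau$. Hence $\Delta U_+=\Delta U_-=\mu$.

By (13), the vector $h=\xi h_++\bar\xi\,T^{-j}h_-$ is interpolating for every integer $j$. We have $U_h=U_++(t-j\vartheta)^+$. So on $I$,
$$\Delta U_h=(1+2|\kappa-j|)\,\mu .$$
By (U4), $|\kappa-j|\ge\frac12$ for all $j$. Thus the continuous function $\kappa$ takes only half-integer values, and is constant. This is a contradiction.

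**Proof of (i).** We construct a rational function of degree substantially less than $n$ whose graph crosses that of $f$ more than $2n$ times. The unused part of the degree is then spent on destroying convergence.

Let $m=\lfloor n\mu(E\setminus I)\rfloor$. Let $(P,Q)$ be the real normalized pair of degree $m$ that interpolates at $2m+1$ independent nodes $x_j$ with law $\mu_*$. Put $r=Qf-P$. We use the notation of §5, with $m$ in place of $n$.

Almost surely all limit families are balanced. Since $U_\varphi\ge\tau-v$, Lemma 8 gives a constant $C_0$, independent of the limit family, such that $U_f>2-C_0$ on $E$ and $U_+>2-C_0$ on $I$. Call an interval *good* if at its endpoints $r$ has opposite signs and modulus at least $e^{-C_0m}$.

*Good intervals in $E\setminus I$.* Take the basis $s^1,s^2$ of §5 real. Since $f$ is algebraic, the Wronskian of $r^1,r^2$ has $O(m)$ zeros. So almost surely, for large $m$ and all $j$, neither this Wronskian nor $r^1$ vanishes within distance $\eta$ of $x_j$. Then $r^2/r^1$ is strictly monotone there, and $r$ has opposite signs on the two sides of $x_j$. Fix such a realization.

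Apply Lemma 7 to the segments $[x_j,x_j+\rho]$ on which $\max|r|<e^{-C_0m}$, and likewise to the segments $[x_j-\rho,x_j]$. Since $U_f>-C_0$, there are only $o(m)$ such segments. So all but $o(m)$ of the nodes lie in disjoint good intervals of length at most $2\rho$.

*Good intervals in $I$.* By (13), on the real axis $r=-2\operatorname{Re}(\xi r_+)$, where $r_+=Qf_+-P$. Let $J$ be a closed interval in the interior of $I$. For each limit family, $U_+$ is harmonic near $J$, and $\partial_yU_+=-\frac12\partial_yt$ on $J$. Write $r_+=\Pi e^{m\Phi}$ as in (S3).

The set $\{x\in J:|\Pi|<e^{-m}\}$ consists of $o(m)$ intervals of total length $o(1)$. On the rest of $J$ we have $|r_+|\ge e^{-C_0m}$. There the argument of $\Pi$ has total variation $o(m)$, while $(\operatorname{Im}\Phi)'\to\frac12\partial_yt$. Consider the points at which $\xi r_+$ is real. They show that $J$ contains at least
$$\frac m{2\pi}\int_J\partial_yt\,dx-o(m)$$
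non-overlapping good intervals. As $L\to\infty$, the derivative $\partial_yt$ stays bounded below on $I$, whereas the density of $\mu$ on $I$ tends to zero. So for large $L$ this number is at least $3n\mu(J)-o(n)$. The bound holds along the whole sequence, since it holds for every limit family.

*The perturbation.* Put $\varepsilon=\mu(I)/2$ and fix a large constant $C_1$. Choose inductively disjoint closed disks $|z-z_i|\le\varrho_i$, $i\ge1$, in the upper half-plane, with union dense in it, and such that
$$\varrho_i\le e^{-2^iC_1/\varepsilon}\operatorname{Im}z_i .$$
With $k_i=\lfloor2^{-i}\varepsilon n\rfloor$, put
$$b_n(z)=\sum_{i:\ k_i\ge1}\left[\Bigl(\frac{\varrho_i}{z-z_i}\Bigr)^{k_i}+\Bigl(\frac{\varrho_i}{z-\bar z_i}\Bigr)^{k_i}\right].$$
This is a real rational function of degree at most $2\varepsilon n\le n-m$. It has $O(\log n)$ terms, each of modulus at most $e^{-C_1n/2}$ on the real axis. Since $|Q|\le L^m$ on $E$, a sufficiently large $C_1$ ensures that $|Qb_n|<e^{-C_0m}$ on $E$ for large $n$. Hence $r-Qb_n$ has a zero inside every good interval.

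Each interval $J\subset E$ thus contains at least $2n\mu(J)-o(n)$ distinct zeros of $r-Qb_n$. For large $n$, the whole of $E$ contains more than $2n+1$ of them. Using partitions of $E$ whose mesh tends to zero slowly, we can select $2n+1$ of these zeros so as to form an $(E,\mu)$-table.

Multiply the pair $(P+Qb_n,\,Q)$ by the denominator of $b_n$. We obtain a pair of polynomials of degree at most $n$ whose remainder vanishes at the selected nodes. For this table, therefore,
$$R_n=P/Q+b_n .$$
By Lemma 6, the functions $P/Q$ are bounded in measure on compact sets. In each of the chosen open disks, and in each of their reflections, one term of $b_n$ grows geometrically and all the others have modulus at most $1$. So $R_n\to\infty$ in measure in each of these disks. Their union is dense in $\mathbb C$. Theorem 3 is proved. ∎
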